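\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\GF}{\mathrm{GF}(2)}
\newcommand{\F}{\mathcal{F}}

\title{Designing Optimal Routing Trees on Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The routing tree problem asks for a tree network of degree three that carries
given multi-commodity demands with minimum congestion. Seymour and Thomas
showed in 1994 that this problem, and the closely related problem of computing
branchwidth, can be solved exactly in planar graphs. Extending their result to
other surfaces, even to the torus, has been a long-standing open problem.

This paper gives exact polynomial-time algorithms for both problems on every
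fixed surface. The algorithms reduce the problems to linear equations over
$\GF$. For Euler genus $g$ the exponent of the running time is $O(g+1)$. For
routing trees this is optimal up to a factor of $\log g$, assuming the
Exponential Time Hypothesis.
\end{abstract}

\section{Introduction}

Suppose that the edge weights of a graph $G=(V,E)$ record how much traffic each
pair of sites exchanges, and that all of this traffic is to be carried by a
tree. An edge of the tree divides the sites into two sets $X$ and
$\bar X=V\setminus X$, its {\em sides}. The {\em load} of the edge is
\[
W(X,\bar X)=\sum_{\{x,y\}\in E,\ x\in X,\ y\in\bar X} w(x,y).
\]
We want a tree whose largest load is as small as possible. We solve two
versions of this problem exactly when $G$ can be drawn on a fixed surface.

\subsection{Routing Tree Problem}

\begin{definition}
A {\em routing tree} has the sites as its leaves, and all its other nodes have
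degree three. Its {\em congestion} is the largest load on an edge. The least
congestion of a routing tree for $G$ is denoted by $\beta_G$, and is also
called the carving width of $G$.
\end{definition}

Seymour and Thomas~\cite{ST} proved that computing $\beta_G$ is NP-hard, and
gave a polynomial-time algorithm, the ``ratcatcher'', for planar graphs. For
general graphs Khuller, Raghavachari and Young~\cite{KRY} gave an
$O(\log n)$-approximation, which becomes $O(\sqrt{\log n})$ with the separators
of Arora, Rao and Vazirani~\cite{ARV}. Bonnet~\cite{Bo} recently showed that
approximation within any constant factor is NP-hard.

We compute an optimal routing tree for an $n$-vertex graph of Euler genus $g$
in time $(2^gn)^{O(g+1)}$ (Section~\ref{sec:main}). The surface need not be
orientable. The weights are arbitrary non-negative integers, and our time
bounds omit a factor polynomial in their bit length. In Section~\ref{sec:hard}
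we show that the exponent is nearly optimal, and that the result does not
extend to all minor-closed classes.

\subsection{Branch Decomposition Problem}

In the second version the leaves of the tree are the {\em edges} of an
unweighted graph. The load of a tree edge is the number of vertices incident to
both of its sides. Such a tree is a {\em branch decomposition}, and the least
congestion is the {\em branchwidth}~\cite{RS10}.

The ratcatcher also computes the branchwidth of planar graphs~\cite{ST}, and Gu
and Tamaki~\cite{GT} construct an optimal decomposition in cubic time.
Inkmann~\cite{In} described the obstructions to small branchwidth on other
surfaces and explained why the planar method does not carry over. Thilikos and
Wiederrecht~\cite{TW} obtained an additive approximation for classes that
exclude both a toroidal and a projective-planar minor. To our knowledge, no
exact polynomial-time algorithm was known for either problem on the torus.

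Our algorithm finds an optimal branch decomposition on every surface, within
the time bound above.

\subsection{Main Ideas}

Call a cut light if its weight is at most $k$. A tree of congestion at most $k$
fails to exist exactly when a certain linear system over $\GF$, with one
unknown for each light cut, has a solution. Our main contribution is to show
that on a surface polynomially many unknowns suffice.

A cut is a collection of closed curves in the dual graph. Suppose we replace an
arc of length at most $k/2$ by a shortest homologous walk. The new cut is
light, {\em and so is its difference from the old cut}. This lets us rewrite
the unknowns and equations for cuts with few arcs in terms of cuts made of few
shortest walks.

We also need an optimal tree whose cuts have few arcs. For routing trees this
follows from the bond carvings of~\cite{ST}. For branch decompositions a new
argument is needed, because a curve can pass through a vertex many times and
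pay for it once.

The linear system comes from the tangles of Robertson and
Seymour~\cite{RS10}, who studied tangles on surfaces through short closed
curves in~\cite{RS11}. A connection between branchwidth and parity equations
appears in the work of Alekhnovich and Razborov~\cite{AR}. Shortest walks of
prescribed topological type were used for cut problems by Erickson and
Nayyeri~\cite{EN} and Colin de Verdi\`ere~\cite{CV}. Recovering a tree from a
decision procedure by merging leaves follows~\cite{ST}.

\section{Preliminaries}

Sets of edges are added modulo two. In such a sum, a walk stands for the set of
edges that it uses an odd number of times. An edge set is {\em even} if all its
degrees are even. The {\em cycle rank} of a graph is the dimension of its space
of even edge sets. For fixed $g$, a cellular embedding of a connected graph of
Euler genus at most $g$ can be found in linear time~\cite{Mo}, so we assume
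that one is given.

Both problems are cases of a problem on hypergraphs. We are given sites and
weighted sets of sites, called nets. The load $f(X)$ is the total weight of the
nets that meet both $X$ and $\bar X$. Weights are non-negative integers, and
{\em a net with more than two sites has weight at most one}. For routing trees
the nets are the edges of $G$. For branch decompositions the sites are the
edges of $G$, and each vertex gives a net of weight one. In both cases the
incidence graph of sites and nets is a subdivision of $G$. It is convenient to
turn the nets into faces.

\begin{definition}
A {\em map} is a connected multigraph $M$ on a set $V$ of at least two
vertices, with loops allowed, that is cellularly embedded in a surface of Euler
genus $g$ and has non-negative integer face weights, such that:
\begin{itemize}
\item $M-v$ is connected for every vertex $v$;
\item a face of weight more than one has a boundary walk of at most two edges;
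\item every edge has a face of weight zero on at least one side.
\end{itemize}
A set $X\subseteq V$ {\em cuts} a face if the face has vertices in both $X$ and
$\bar X$. The load $f(X)$ is the total weight of the faces cut by $X$.
\end{definition}

\begin{lemma}\label{lem:map}
The hypergraph problem, with an incidence graph embedded in Euler genus $g$,
reduces in polynomial time to finding optimal routing trees for maps of Euler
genus at most $g$ and of linear size.
\end{lemma}

\begin{proof}
Discard the nets with fewer than two sites. The components of the incidence
graph can be solved separately and their trees joined by edges of load zero. So
assume that it is connected and has at least two sites.

Replace each net node by a cycle through its sites, in their order around the
node. This cycle bounds a face, which receives the weight of the net. In every
other face place a dummy vertex, join it to all corners of the face, and give
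the resulting triangles weight zero. Every face is now bounded by a cycle.
Hence consecutive neighbors of a vertex $v$ are connected in $M-v$, and $M-v$
is connected. The other two conditions are immediate. Loads do not depend on
the dummy vertices, so dummy leaves can be added to a tree or removed from it
without changing its congestion.
\end{proof}

Let $\delta(X)$, the {\em cut} of $X$, be the set of edges of $M$ between $X$
and $\bar X$. It determines the pair $\{X,\bar X\}$, and
$\delta(X)+\delta(Y)=\delta(X\triangle Y)$. A face is cut by $X$ exactly when
its boundary contains an edge of $\delta(X)$. Therefore
\begin{equation}\label{eq:mono}
\delta(X)\subseteq\delta(Y)\quad\mbox{implies}\quad f(X)\le f(Y).
\end{equation}
If $X$ and $\bar X$ both induce connected subgraphs, we obtain $M/X$ by
contracting a spanning tree of $M[X]$, keeping all loops and faces. This is
again a map on the same surface, and loads are preserved.

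Let $D$ be the dual of $M$. It has the same edges as $M$, and its vertices are
the faces of $M$, with their weights. Thus $f(X)$ is the weight of the vertices
of $D$ incident to $\delta(X)$. The cuts of $M$ form a subspace of the even
edge sets of $D$, of codimension $g$ by Euler's formula. By linear algebra we
can assign to each edge a {\em label} in $\GF^g$ so that an edge set is a cut
if and only if it is even in $D$ and its labels sum to zero. The label of a
walk is the sum of the labels along it.

\begin{definition}
Fix an integer $k\ge0$. A set $X$ and its cut are {\em light} if $f(X)\le k$. A
routing tree is light if its congestion is at most $k$. A set is {\em
buildable} if it is light and either has at most one element or is the disjoint
union of two smaller buildable sets. A set $X$ is {\em displayed} if $X$ and
$\bar X$ are both nonempty and buildable.
\end{definition}

The displayed sets are exactly the sides of edges of light trees. Since $f$ is
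symmetric and submodular, the duality theorem of Robertson and
Seymour~\cite{RS10} applies to it (see also~\cite{GGRW}).

\begin{theorem}\label{thm:tangle}
Suppose that all single vertices are light and that no light tree exists. Then
there is a family of light sets, called a {\em tangle}, that contains exactly
one side of every light cut and all single vertices, and in which no three
members (not necessarily distinct) cover $V$.
\end{theorem}

\section{Routing Tree Problem on a Surface}\label{sec:main}

Throughout this section $M$ is a map, $r$ is a fixed vertex of $M$, and
\[
b=150(g+1),\qquad s=9(b+g).
\]
We make no attempt to optimize constants.

\subsection{Lower Bounds}

A function $\varphi$ from a family of cuts to $\GF$ is {\em additive} if
$\varphi(Z+Z')=\varphi(Z)+\varphi(Z')$ whenever $Z$, $Z'$ and $Z+Z'$ all belong
to the family. Additive functions give exact lower bounds on the congestion.

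\begin{lemma}\label{lem:parity}
Suppose that all single vertices are light. There is no light tree if and only
if there is an additive function $\varphi$ on the light cuts with
$\varphi(\delta(r))=1$ and $\varphi(\delta(v))=0$ for all $v\ne r$.
\end{lemma}

\begin{proof}
Suppose that both $\varphi$ and a light tree exist. Root the tree at the leaf
$r$. At an internal node, the cut of the parent edge is the sum of the cuts of
the two child edges. By induction from the leaves, $\varphi$ vanishes on the
cut of every tree edge. This contradicts $\varphi(\delta(r))=1$.

If there is no light tree, take a tangle. Let $\varphi(Z)=1$ if the side of $Z$
in the tangle contains $r$, and $\varphi(Z)=0$ otherwise. Suppose that $X$ and
$Y$ are in the tangle and $X\triangle Y$ is light. The sets $X$, $Y$ and
$\overline{X\triangle Y}$ cover $V$, so $X\triangle Y$ is in the tangle. Hence
$\varphi$ is additive, and it has the required values on single vertices.
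\end{proof}

\subsection{Trees with Few Components}

We show next that a light tree can be chosen so that the sides of its edges
have few components in $M$. Loops are ignored when we speak of neighbors and
independent sets. By (\ref{eq:mono}), every subset of a light independent set
is buildable.

\begin{lemma}\label{lem:component}
If $X$ is displayed, so is every component $Y$ of $M[X]$.
\end{lemma}

\begin{proof}
For $S\subseteq X$, both $\delta(S\cap Y)$ and $\delta(S\setminus Y)$ are
contained in $\delta(S)$. Applying this to the sets used to build $X$ shows
that $Y$ and $X\setminus Y$ are buildable. Then so is the light set
$\bar Y=\bar X\cup(X\setminus Y)$.
\end{proof}

\begin{lemma}\label{lem:key}
If $M$ has a light tree and more than $b$ vertices, then there is a displayed
set $X$ such that neither $X$ nor $\bar X$ is independent.
\end{lemma}

\begin{proof}
Assume that there is no such set. Direct each edge of a light tree away from an
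independent side, directing leaf edges away from their leaves. Some internal
node is a sink. It partitions $V$ into three nonempty light independent sets
$A,B,C$, which we call colors. Each statement below holds for every permutation
of the colors.

Ignore the faces with a single vertex, since they are never cut. List the
vertices along the boundary walk of any other face, merging consecutive
repetitions, and call the entries {\em visits}. Consecutive visits have
different colors. So a face is cut by every color that appears on it. A face
with more than two visits has weight at most one. A {\em crossing} is a face of
weight one that has exactly two colors and at least four visits.

\medskip\noindent{\em Step 1: every vertex has neighbors in both other colors.}
Suppose that $a\in A$ has all its neighbors in $B$. By (\ref{eq:mono}) the set
$B\cup\{a\}$ is light. Hence it is displayed, and it is not independent. Its
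complement must be independent, so no edge joins $A$ to $C$. Then $\delta(B)$
contains all non-loop edges, every set is light, and every nonempty proper
subset of $V$ is displayed. But $M$ has at least four vertices and no cut
vertex, so it has two disjoint non-loop edges. This contradicts our assumption.

\medskip\noindent{\em Step 2: if $|A|\ge2$, every vertex of $A$ lies on at
least two crossings.}
Partition $A$ into nonempty sets $A_1$ and $A_2$. By Step~1, neither
$B\cup A_1$ nor its complement $C\cup A_2$ is independent. If they were light
they would be displayed. Since weights are integers,
\begin{equation}\label{eq:move}
f(B\cup A_1)\ge k+1\ge f(B)+1.
\end{equation}
The same holds with $C$ in place of $B$, and so
\[
f(B\cup A_1)-f(B)+f(C\cup A_1)-f(C)\ge2.
\]
A face contributes zero to the left side if it misses $A_1$ or has three
colors. A two-colored face that meets $A_1$ but not $A_2$ contributes equal and
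opposite amounts to the two differences. A two-colored face that meets both
$A_1$ and $A_2$ contributes its weight, and is a crossing if this weight is
positive. Taking $|A_1|=1$ proves the claim.

\medskip
We now draw a bipartite multigraph $J_A$ on the surface. Place a node in each
face of weight one that has at least two visits to $A$. Join it, inside the
face, to the visited vertex of $A$, by one edge for each such visit.

\medskip\noindent{\em Step 3: the cycle rank of $J_A$ is at most $g$.}
The first homology of the surface over $\GF$ has dimension $g$. If the cycle
rank were larger, some nonempty even subgraph $J'$ of $J_A$ would be a
boundary. That is, the components of the complement of $J'$ in the surface
could be painted red and blue, with different paints on the two sides of each
edge of $J'$.

The graph $J'$ meets $M$ only in vertices of $A$. Each such vertex $a$ has a
red and a blue neighbor. Indeed, an edge of $J'$ at $a$ comes from a visit, and
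the preceding and following visits of that face are outside $A$ and lie on
opposite sides of this edge. If $a$ were the only vertex of $M$ on $J'$, then
$M-a$ would be disconnected. So $J'$ contains a second vertex $a'\in A$.

Let $S$ and $S'$ be the red and the blue vertices of $B\cup C$. A face that
misses $A$ has all its vertices in $S$ or all in $S'$. Hence each face cut by
$S$, by $S'$ or by $S\cup\{a\}$ is cut by $A$, and these three sets are light.
The set $S=(S\cap B)\cup(S\cap C)$ is buildable, and so is $S'$. It follows
that $S\cup\{a\}$ and its complement $S'\cup(A\setminus\{a\})$ are buildable.
The first contains $a$ and a neighbor of $a$, and the second contains $a'$ and
a neighbor of $a'$. This contradicts our assumption.

\medskip\noindent{\em Step 4: there are many disjoint crossings.}
Every non-isolated node of $J_A$ has degree at least two. For vertices of $A$
this follows from Step~2, or directly from the construction if $|A|=1$. By
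Step~3, the sum of $\deg-2$ over these nodes is at most $2g$. So the nodes of
degree at least three have total degree at most $6g$.

Call a vertex of $A$ {\em regular} if it and its neighbors in $J_A$ have degree
at most two, and similarly for $B$ and $C$. Each color has at most $6g$
irregular vertices, of total degree at most $12g$. The colors alternate around
a crossing, so a crossing is a node in the graphs of both of its colors. Hence
a regular vertex lies on at most two crossings, and each of these has exactly
four visits.

Call a crossing {\em clean} if all its vertices are regular. At most $36g$
crossings are not clean, and each has at most three regular vertices. By
Step~2, all but $3+18g+108g$ vertices lie on clean crossings. This leaves more
than $144$ vertices. A clean crossing, together with the clean crossings that
share a vertex with it, covers at most $16$ vertices. So we can greedily choose
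ten vertex-disjoint clean crossings. Four of them have the same two colors, say
$A$ and $B$. Let their vertex sets be $U_1,\dots,U_4$.

A face of positive weight that contains a regular vertex of $A$ has at most two
visits to $A$. Hence $\sum_i f(U_i\cap A)\le 2f(A)$, and likewise for $B$. It
follows that $\sum_i f(U_i)\le4k$. So some $U=U_i$ is light, and therefore
buildable.

\medskip\noindent{\em Step 5: the set $U$ can be moved to $C$.}
We claim that
\begin{equation}\label{eq:three}
\sum_{\Gamma\in\{A,B,C\}}\bigl(f(\Gamma\cup U)-f(\Gamma)\bigr)\le2.
\end{equation}
The crossing with vertex set $U$ contributes $-2$. Any other face whose
vertices are all inside $U$ or all outside $U$ contributes at most zero. A face
that meets both $U$ and $\bar U$ is cut by at least two colors. So it
contributes at most zero if it has three colors, or if its vertices outside $U$
have one color. In the remaining case it has two colors, and both appear
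outside $U$. Such a face contributes its weight, which is one if it is a
crossing and zero otherwise. Each vertex of $U$ lies on at most one further
crossing. The sum is therefore at most $4-2$, as claimed.

The sets $U\cap A$ and $U\cap B$ are nonempty proper subsets of $A$ and $B$. By
(\ref{eq:move}), the terms for $A$ and $B$ in (\ref{eq:three}) are each at
least one. Hence $f(C\cup U)\le f(C)\le k$. So $C\cup U$ and its complement
$(A\setminus U)\cup(B\setminus U)$ are buildable. The first contains $U$ and
the second contains another $U_j$, so neither is independent. This final
contradiction proves the lemma.
\end{proof}

\begin{lemma}\label{lem:structure}
Suppose that $M$ has a light tree.
\begin{enumerate}
\item[(a)] If $|V|>b$, there is a displayed set $X$ with $2\le|X|<b$ such that
$M[X]$ and $M[\bar X]$ are connected.
\item[(b)] There is a light tree in which the three branches at each internal
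node induce at most $b$ components of $M$ in total.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Take the set given by Lemma~\ref{lem:key}, and let $Y$ be one of its
components with at least two vertices. Since $\bar Y$ is not independent, it
has a component $X$ with at least two vertices. By Lemma~\ref{lem:component},
applied twice, $X$ is displayed. Every component of $\bar Y$ has a neighbor in
$Y$, so $\bar X$ is connected. Thus there is a displayed set $X$ such that both
$X$ and $\bar X$ are connected and have at least two vertices.

Choose such an $X$ of minimum size. If $|X|\ge b$, the map $M/\bar X$ has a
light tree and more than $b$ vertices, so it has such a set too. The side that
avoids the contracted vertex is a proper subset of $X$. It has all the stated
properties in $M$, because $\bar X$ is connected and buildable. This
contradicts the choice of $X$.

(b) We use induction on $|V|$. If $|V|\le b$, any light tree will do. Otherwise
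take $X$ from (a), and take trees for $M/X$ and $M/\bar X$ by induction. Delete
the two contracted leaves and join their neighbors. The result is a light tree
for $M$. Expanding a vertex into a connected set does not change the number of
components at any node.
\end{proof}

\subsection{The Routing Tree Algorithm}

\paragraph{Discussion.}
We now replace the system of Lemma~\ref{lem:parity} by a small one. All walks
below are in the dual $D$. The {\em length} of an edge is half the sum of the
weights of its ends. The length of a closed walk is then at least the weight of
its vertex set, provided that it has an edge. So a sum of closed walks, each of
label zero, is a light cut if their total length is at most $k$.

For each unordered pair of vertices of $D$, possibly equal, and each label
attained by a walk between them, fix one shortest such walk. These {\em fixed
walks} are found by shortest-path computations in the graph whose nodes are the
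pairs (vertex, label). For a walk $P$, let $P^*$ be the fixed walk with the
same ends and label.

A walk is {\em short} if it has at least one edge and length at most $k/2$. If
a short walk $R$ is a concatenation $P_1\cdots P_j$, then
\begin{equation}\label{eq:loops}
R+R^*\quad\mbox{and}\quad P_1^*+\cdots+P_j^*+R^*\quad\mbox{are light cuts.}
\end{equation}

Let $K$ be a union of cuts, viewed as a subgraph of $D$ without isolated
vertices. Its minimum degree is at least two. Choose a set of {\em breakpoints}
that contains every vertex of degree more than two and at least one vertex of
each component. The breakpoints divide $K$ into {\em arcs}, which are paths or
cycles with no breakpoint in their interior. We call this a {\em division} if
all arcs are short. Every cut contained in $K$ is a union of arcs, and so
inherits a division.

\begin{lemma}\label{lem:arcs}
(a) If $K$ is a union of light cuts and $M-K$ has at most $b$ components, then
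$K$ has a division with at most $s$ arcs.

(b) Given a division of a light cut $Z$, replacing any of its arcs $P$ by the
walks $P^*$ yields a light cut.
\end{lemma}

\begin{proof}
(a) The cuts contained in $K$ form a space of dimension at most $b-1$. They are
the even subsets of $K$ of label zero, so $K$ has cycle rank at most $b+g$.
Take as breakpoints the vertices of degree more than two, and one vertex on
each component that is a cycle. This gives at most $3(b+g)$ arcs. Each lies in
a light cut, and so has length at most $k$. Each of its edges has an end of
weight zero, and so is short. Split the arc into its longest short prefix, the
next edge, and the rest. The nonempty parts are short.

(b) The replacement preserves degree parities and the label sum, so the result
is a cut. The weight of $Z$ is the weight of its breakpoints plus the weights
of the interiors of its arcs. The walk $P^*$ has the same ends as $P$ and is no
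longer, so its interior weighs no more than that of $P$.
\end{proof}

Let $\F$ be the family of light cuts that are sums of at most $2s$ fixed walks
and single edges. We introduce an unknown $\varphi(Z)\in\GF$ for each
$Z\in\F$. For a short concatenation $PQ$ put
\[
\tau(P,Q)=\varphi\bigl(P^*+Q^*+(PQ)^*\bigr).
\]
Define $\psi$ on short walks, one edge $e$ at a time, by
\[
\psi(e)=\varphi(e+e^*),\qquad \psi(Pe)=\psi(P)+\psi(e)+\tau(P,e).
\]
Finally, for a light cut $Z$ with a division into arcs $P_1,\dots,P_j$, where
$j\le2s$, put
\begin{equation}\label{eq:Phi}
\Phi(Z)=\varphi(P_1^*+\cdots+P_j^*)+\psi(P_1)+\cdots+\psi(P_j).
\end{equation}
By (\ref{eq:loops}) and Lemma~\ref{lem:arcs}(b), every argument of $\varphi$
here is in $\F$. Thus $\Phi(Z)$ is an explicit linear form in the unknowns.

Suppose that all single vertices are light. Each graph $M-\delta(v)$ has two
components, so Lemma~\ref{lem:arcs}(a) provides a division of $\delta(v)$ with
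at most $s$ arcs. Using these divisions, our linear system is
\begin{align}
\varphi(Z)+\varphi(Z')&=\varphi(Z+Z')
  &&\mbox{whenever } Z,\ Z',\ Z+Z'\in\F,\label{eq:add}\\
\Phi(\delta(r))=1,\quad \Phi(\delta(v))&=0
  &&\mbox{for all } v\ne r.\label{eq:leaf}
\end{align}
The algorithm is given in Fig.~\ref{fig:alg}. We find the least feasible $k$ by
binary search and then call {\sc Surface-Tree}.

\begin{figure}[htb]
\centering
\fbox{\begin{minipage}{0.93\textwidth}
\begin{tabbing}
99\ \=\quad\ \=\quad\ \=\kill
{\sc Feasible}$(M,k)$ \ --- \ {\it Decide whether a light tree exists.}\\
1\>{\bf If} $f(\{v\})>k$ for some vertex $v$ {\bf then Return} false.\\
2\>Compute the labels, the fixed walks and the family $\F$.\\
3\>{\bf Return} true if and only if (\ref{eq:add})--(\ref{eq:leaf}) has no
solution.\\[2ex]
{\sc Surface-Tree}$(M,k)$ \ --- \ {\it Find a light tree, given that one
exists.}\\
1\>{\bf If} $|V|\le b$ {\bf then Return} a light tree found by exhaustive
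search.\\
2\>{\bf For} each $X$ with $2\le|X|<b$ and $M[X]$, $M[\bar X]$ connected:\\
3\>\>{\bf If} $X$ is buildable and {\sc Feasible}$(M/X,k)$ {\bf then}\\
4\>\>\>Let $T$ be {\sc Surface-Tree}$(M/X,k)$.\\
5\>\>\>Replace the contracted leaf of $T$ by a binary tree\\
\>\>\>that builds $X$. {\bf Return} the result.
\end{tabbing}
\end{minipage}}
\caption{Exact Algorithm to Find a Routing Tree}
\label{fig:alg}
\end{figure}

\paragraph{Analysis.}
The main point is that the equations (\ref{eq:add}) force $\Phi$ to be well
defined and additive on the cuts that we need.

\begin{lemma}\label{lem:extend}
Let $\varphi$ satisfy (\ref{eq:add}).
\begin{enumerate}
\item[(a)] For a light cut $Z$, the value $\Phi(Z)$ is the same for all
divisions with at most $s$ arcs and all directions of the arcs.
\item[(b)] If $Z$, $Z'$ and $Z+Z'$ are light cuts and $M-(Z\cup Z')$ has at
most $b$ components, then $\Phi(Z+Z')=\Phi(Z)+\Phi(Z')$.
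\end{enumerate}
\end{lemma}

\begin{proof}
Let $PQR$ be a short concatenation of three nonempty walks. By
(\ref{eq:loops}) and (\ref{eq:add}),
\begin{align*}
\tau(P,Q)+\tau(PQ,R)&=\varphi\bigl(P^*+Q^*+R^*+(PQR)^*\bigr)\\
&=\tau(Q,R)+\tau(P,QR).
\end{align*}
We deduce that every short concatenation $PQ$ satisfies
\begin{equation}\label{eq:split}
\psi(PQ)=\psi(P)+\psi(Q)+\tau(P,Q).
\end{equation}
If $Q$ is one edge, this is the definition. If $Q=Q'e$, then induction and the
identity above give
\begin{align*}
\psi(PQ)&=\psi(P)+\psi(Q')+\psi(e)+\tau(P,Q')+\tau(PQ',e)\\
&=\psi(P)+\psi(Q')+\psi(e)+\tau(Q',e)+\tau(P,Q),
\end{align*}
which is (\ref{eq:split}). The edge set $P^*$ does not depend on the direction
of $P$. By (\ref{eq:split}) and induction, neither does $\psi(P)$.

(a) Add a breakpoint that splits an arc into $P$ and $Q$, and suppose that the
number of arcs stays at most $2s$. By (\ref{eq:add}), the first term of
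(\ref{eq:Phi}) changes by $\tau(P,Q)$. By (\ref{eq:split}), so does the sum of
the other terms. Hence $\Phi(Z)$ is unchanged. A division has no more
breakpoints than arcs. So two divisions with at most $s$ arcs have a common
refinement with at most $2s$ arcs, and they give the same value.

(b) Take a division of $Z\cup Z'$ from Lemma~\ref{lem:arcs}(a). By (a), we may
use it to evaluate $\Phi$ on all three cuts. Each arc lies in exactly two of
them, so the $\psi$ terms cancel. The three arguments of $\varphi$ belong to
$\F$ and sum to zero, so the remaining terms cancel by (\ref{eq:add}).
\end{proof}

\begin{theorem}[Correctness]\label{thm:correct}
{\sc Feasible}$(M,k)$ returns true if and only if $M$ has a light tree. In that
case {\sc Surface-Tree}$(M,k)$ finds one.
\end{theorem}

\begin{proof}
We may assume that all single vertices are light.

{\em Case 1: $M$ has a light tree.} Take the tree of
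Lemma~\ref{lem:structure}(b), and suppose that the system has a solution. By
Lemma~\ref{lem:extend}, $\Phi$ has a well-defined value on the cut of each tree
edge, and the three values at each internal node sum to zero. Summing over the
internal nodes gives $\sum_v\Phi(\delta(v))=0$. (If $|V|=2$ this holds because
the two cuts coincide.) This contradicts (\ref{eq:leaf}).

{\em Case 2: $M$ has no light tree.} Let $\varphi$ be the additive function on
{\em all} light cuts given by Lemma~\ref{lem:parity}. Its restriction to $\F$
satisfies (\ref{eq:add}). We claim that $\psi(P)=\varphi(P+P^*)$ for every
short walk $P$. This holds for single edges. If $Pe$ is short, then
$(P+P^*)+(e+e^*)$ is a light cut, since it is a sum of two closed walks of
label zero and total length at most $k$. Adding $P^*+e^*+(Pe)^*$ to it gives
the light cut $Pe+(Pe)^*$. The claim follows by induction and two uses of
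additivity.

Now replace the arcs $P$ of $\delta(v)$ by $P^*$, one at a time. Every
intermediate cut is light by Lemma~\ref{lem:arcs}(b), so each replacement
changes $\varphi$ by $\psi(P)$. Hence $\Phi(\delta(v))=\varphi(\delta(v))$, and
(\ref{eq:leaf}) holds. The system has a solution.

It remains to consider {\sc Surface-Tree}. By Lemma~\ref{lem:structure}(a),
some set passes the test in Line~3. For any set that passes, $M/X$ is a smaller
map with a light tree, and Line~5 turns this tree into a light tree for $M$.
\end{proof}

\begin{theorem}
An optimal routing tree for a map with $m$ edges can be found deterministically
in time $(2^gm)^{O(g+1)}$.
\end{theorem}

\begin{proof}
There are $O(2^gm^2)$ fixed walks, so $\F$ can be listed in time
$(2^gm)^{O(g+1)}$. The system has $|\F|$ unknowns and at most $|\F|^2+|V|$
equations, and is solved by Gaussian elimination. The recursion has depth less
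than $|V|$ and examines at most $|V|^b$ sets at each level. Whether a set of at
most $b$ vertices is buildable is decided by dynamic programming over its
subsets. The binary search takes a number of rounds logarithmic in the total
weight.
\end{proof}

A simple graph of Euler genus $g$ has $O(n+g)$ edges. Lemma~\ref{lem:map} now
gives our main result.

\begin{corollary}\label{cor:main}
For an $n$-vertex graph embedded in a surface of Euler genus $g$, each of the
following can be computed deterministically in time $(2^gn)^{O(g+1)}$:
\begin{itemize}
\item a routing tree of minimum congestion, for arbitrary non-negative integer
edge weights;
\item a branch decomposition of minimum width.
\end{itemize}
\end{corollary}

\noindent
{\bf Note:}
A branch decomposition of width $k\ge2$ yields a tree decomposition with bags
of size at most $3k/2$, and a graph of branchwidth $k$ needs a bag of size at
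least $k$~\cite{RS10}. So treewidth plus one can be approximated within $3/2$
in polynomial time on every fixed surface, as it can in the plane.

\section{General Demand Graphs}\label{sec:hard}

In this section we give two limits on improving Corollary~\ref{cor:main} for
routing trees. Both come from the following problem.

\medskip\noindent
{\bf Min-Max Three-Way Cut Problem:}
Given a weighted graph $H$ with terminals $t_1,t_2,t_3$, partition its vertices
into sets $V_i\ni t_i$ so as to minimize $\max_iW(V_i,\bar V_i)$. Let $\mu(H)$
be the minimum.

\medskip
Let $L$ be one more than the total weight of $H$. Form $G$ by adding vertices
$s_1,s_2,s_3$ and a complete graph on the six vertices $s_i,t_i$. The new edges
$\{s_i,t_i\}$ have weight $2L$, and the other twelve have weight $L$. The new
edges contribute $6L$ to a cut that separates one of the six vertices from the
rest, and $8L$ to a cut that separates a pair $\{s_i,t_i\}$ from the rest. They
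contribute at least $10L$ to any other cut that splits the six. We claim that
\[
\beta_G=8L+\mu(H).
\]
Given an optimal partition, take any binary tree on each $V_i$, make $s_i$ the
sibling of its root, and join the three resulting trees at a central node. The
central edges have loads $8L+W(V_i,\bar V_i)$, with $W$ measured in $H$. All
other loads are below $7L$. So $\beta_G\le8L+\mu(H)<9L$.

Conversely, restrict an optimal routing tree to the six vertices and suppress
nodes of degree two. Each of the three internal edges must cut off a pair
$\{s_i,t_i\}$, so these edges meet at a node. In the full tree this node
defines a partition of $H$ that separates the terminals. One of its edges has
load at least $8L+\mu(H)$, which proves the claim.

In the {\em three-terminal cut problem} the goal is instead to minimize the
total weight of the edges between the three parts. Focke, H\"orsch, Li and
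Marx~\cite{FHLM} showed that, under the Exponential Time Hypothesis, it cannot
be solved on unweighted graphs of genus $g$ in time $F(g)\,n^{o(g/\log g)}$ for
any function $F$. Take an instance with optimum $c$. Let $H$ consist of three
copies of it, glued at the terminals using the three cyclic shifts. Every
partition of $H$ that separates the terminals has
$\sum_iW(V_i,\bar V_i)\ge6c$. Using the same optimal solution in each copy
makes every term equal to $2c$. Thus $\mu(H)=2c$. Adding an edge or identifying
two vertices raises the Euler genus by at most two, so $G$ has Euler genus
$O(g+1)$.

\begin{theorem}
Under the Exponential Time Hypothesis, $\beta_G$ cannot be computed in time
$F(g)\,n^{o(g/\log g)}$ for any function $F$, even if the weights are
polynomially bounded.
\end{theorem}

Next let positive integers $x_1,\dots,x_m$ with sum $2S$ be an instance of
{\sc Partition}, and put $x_0=S$. Let $H$ have a vertex for each $x_j$, joined
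to all three terminals by edges of weight $x_j$. A part whose numbers sum to
$y$ has cut weight $3S+y$. Hence $\mu(H)=4S$ exactly when the instance is
solvable. The graph $G$ is a complete graph on six vertices with further
vertices attached to one triangle, so it has treewidth five.

\begin{theorem}
With weights written in binary, computing $\beta_G$ is NP-hard for graphs of
treewidth five, and hence for graphs with no $K_7$ minor.
\end{theorem}

The last reduction needs large weights, and says nothing about branch
decompositions. We leave open whether branchwidth can be computed in polynomial
time in every proper minor-closed class.

\end{document}
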